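# On the Eisenbud–Mazur Conjecture and Prime Ideals Arising from Gorenstein Algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Eisenbud–Mazur conjecture asserts that $P^{(2)}\subset\mathfrak MP$ for every prime ideal $P$ of a regular local ring $(R,\mathfrak M)$ containing a field of characteristic zero. We show that the conjecture is false, and that it remains false with any fixed symbolic power in place of the square. For every $k\ge2$ and every field we construct a prime ideal $P$ in a power series ring such that $R/P$ is a one-dimensional Gorenstein domain and $P^{(k)}\not\subset\mathfrak MP$. The construction also works over complete discrete valuation rings, and it yields finite flat Gorenstein domains over $\mathbb Z_p$ with non-trivial evolutions. The ideals arise from finite-dimensional Gorenstein algebras, through a criterion stated in terms of a projection onto the socle.

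## 1. Introduction

Let $R$ be a regular local ring with maximal ideal $\mathfrak M$. The $k$th symbolic power of a prime ideal $P\subset R$ is $P^{(k)}:=P^kR_P\cap R$. For a radical ideal one intersects the symbolic powers of its minimal primes. The Eisenbud–Mazur conjecture says that if $R$ contains a field of characteristic zero, then
$$P^{(2)}\subset\mathfrak MP,\tag{1.1}$$
that is, no minimal generator of $P$ lies in $P^{(2)}$. It is stated in the literature both for prime ideals and for radical ideals (see [EM] and the survey [DDGHN]).

The problem came from the work of Wiles and Taylor–Wiles on Hecke algebras. An *evolution* of a local algebra $T$ over a ring $\Lambda$ is a surjection $T_1\to T$ of local $\Lambda$-algebras essentially of finite type for which $\Omega_{T_1/\Lambda}\otimes T\to\Omega_{T/\Lambda}$ is an isomorphism. It is *trivial* if $T_1\to T$ is an isomorphism. Eisenbud and Mazur showed that, under a separability assumption, a reduced algebra has only trivial evolutions exactly when its defining ideal satisfies (1.1). They found non-trivial evolutions of reduced algebras over fields of every positive characteristic. They left open the case of characteristic zero and the arithmetic case of reduced algebras flat over a discrete valuation ring. A related question on differential dependence goes back to Scheja and Storch [SS].

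Inclusion (1.1) is known for quasi-homogeneous ideals in characteristic zero, for monomial ideals and for licci ideals [EM]. Further cases are treated in [HR], [Hü], [HüH], and a failure of (1.1) in mixed characteristic appears in [KR]. For an arbitrary prime of height $c$ in a regular local ring containing a field, Hochster and Huneke proved that $P^{(c+1)}\subset\mathfrak MP$ [HoH]. We know of no earlier counterexample to the conjecture.

Our first result is a counterexample for radical ideals that can be checked by hand. It is given by the polynomial
$$F=\sum_{j=1}^4x_{1j}x_{2j}x_{3j}-\sum_{i=1}^3x_{i1}x_{i2}x_{i3}x_{i4}\tag{1.2}$$
(see Proposition 2.1). A perturbation of $F$ also answers a question usually attributed to Huneke (see [Hü], [HS]). Let $f\in\mathfrak m\subset\mathbb C[[x]]$ have Jacobian ideal $J(f)$. It is classical that $f$ lies in the integral closure of $\mathfrak mJ(f)$, and the question is whether $f\in\mathfrak m\,\overline{J(f)}$. The answer is negative even for isolated singularities.

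Our main result is Corollary 2.4. It gives counterexamples that are prime ideals of complete rings, with one-dimensional Gorenstein quotient, for every symbolic power and over every field or complete discrete valuation ring. In particular, the exponent in the Hochster–Huneke theorem cannot be replaced by any constant. Corollary 2.5 then settles both cases of the question on evolutions. We do not try to minimize the number of variables.

Our setting resembles that of Isaev's paper [I], whose notation we follow. There a finite-dimensional Gorenstein algebra $A$ is studied through a projection $\pi$ onto its socle and the non-degenerate form $b_\pi(a,c)=\pi(ac)$. The affine homogeneity of an associated hypersurface is reduced to the question of how automorphisms of $A$ move $\pi$, and for graded $A$ multiples of the Euler derivation provide the required motion. Algebras for which homogeneity fails are given in [FK], [AZ].

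The Euler derivation is also the reason why (1.1) holds in the graded case. We regard a minimal generator of an ideal as a socle element detected by $\pi$, and we look for pairs $(A,\pi)$ in which every derivation kills the socle. It is well known that Milnor algebras of non-quasi-homogeneous singularities give non-trivial evolutions of non-reduced algebras. The difficulty is to reach reduced ones. We do so by imposing a condition on each quotient $A/\operatorname{Ann}(x_j)$ separately. In example (1.2) all these quotients are graded, but their gradings are incompatible.

Definitions and precise statements are collected in Section 2. The two main theorems are proved in Sections 3 and 4.

## 2. Statement of Results

Throughout, $\Lambda$ is either a field or a complete discrete valuation ring with uniformizer $\varpi$. In the first case we set $\varpi:=0$. Let
$$\mathbb F:=\Lambda/(\varpi),\qquad S:=\Lambda[x_1,\dots,x_n],\qquad\mathfrak m:=(x_1,\dots,x_n),$$
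and let $\varepsilon:S\to\mathbb F$ send a polynomial to the residue of its constant term.

We call a $\Lambda$-linear map $\pi:S\to\mathbb F$ *finite* if it vanishes on some power of $\mathfrak m$. Such a map extends to $\Lambda[[x]]$. If $\pi\neq0$, then
$$A_\pi:=S/\{g\in S:\pi(gS)=0\}$$
is a finite-dimensional local $\mathbb F$-algebra on which the form $b_\pi$ is non-degenerate, so it is Gorenstein. For $j=1,\dots,n$ define the ideal
$$I_j(\pi):=\{g\in\mathfrak m:\pi(x_jgS)=0\}.$$
It consists of the elements of $\mathfrak m$ that annihilate $x_j$ in $A_\pi$.

Let $k\ge1$. We say that a finite map $\pi$ has *Property* $(\mathrm Q_k)$ if there is $F\in S$ with
$$\pi(F)=1\quad\text{and}\quad F\in I_j(\pi)^k\ \text{ for } j=1,\dots,n.\tag{2.1}$$
The powers here are ordinary powers. Writing $g=g(0)+\sum x_jg_j$, we deduce from (2.1) that
$$\pi(Fg)=\varepsilon(g)\quad\text{for all }g\in S.\tag{2.2}$$
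Thus $F$ spans the socle of $A_\pi$, and $g\mapsto\pi(g)F$ is a projection onto the socle.

We begin with the basic example. Let $\mathcal E:=\{1,2,3\}\times\{1,2,3,4\}$, and call the three rows and four columns of $\mathcal E$ its *lines*. We will use the following fact twice.

$(*)$ If $r$ and $c$ are the row and the column through $e\in\mathcal E$, then every other line has at least two cells outside $r\cup c$.

Take twelve variables $x_e$, $e\in\mathcal E$, and put $x_v:=\prod_{e\in v}x_e$ for every line $v$. For $e$, $r$, $c$ as in $(*)$, set $U_e:=x_r/x_e$ and $V_e:=x_c/x_e$. Let $J_e\subset\mathbb F[[x]]$ be the ideal generated by $x_e$, the six variables outside $r\cup c$, and $V_e-U_e$.

**Proposition 2.1.** *Let $F$ be the polynomial* (1.2).

(i) *For every field $\mathbb F$, the ideal $I:=\bigcap_eJ_e$ of $\mathbb F[[x]]$ is radical and unmixed, and $F\in I^{(2)}\setminus\mathfrak mI$.*

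(ii) *Let $\mathbb F=\mathbb C$. For general constants $\alpha_e$, the polynomial $f:=F+\sum_e\alpha_ex_e^5$ has an isolated critical point at the origin, and $f\notin\mathfrak m\,\overline{J(f)}$ in $\mathbb C[[x]]$.*

**Proof:** The series $V_e-U_e$ is irreducible. Indeed, two non-unit factors would have the two variables of $V_e$ as their linear parts, up to scalars. Setting these variables to zero would then write $U_e$ as a product of two series of order at least $2$, whereas $U_e$ has order $3$. Hence each $J_e$ is a prime of height $8$, and $I$ is radical and unmixed.

By $(*)$ we have
$$F=x_e(V_e-U_e)+\sum_{v\not\ni e}\pm x_v\in J_e^2$$
for every $e$. Therefore $F\in I^{(2)}$.

Let $\pi(g)$ be the sum of the coefficients of the seven monomials $x_v$ in $g$. Then $\pi(x_eg)$ is the sum of the coefficients of $U_e$ and $V_e$ in $g$. Suppose that $g\in J_e$, and write $g\equiv q\cdot(V_e-U_e)$ modulo the seven variables lying in $J_e$. The two coefficients are then $-q(0)$ and $q(0)$. Thus $\pi(x_eJ_e)=0$, and so $\pi(\mathfrak mI)=0$. On the other hand, $\pi(F)=4-3=1$. This proves (i).

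The linear system spanned by $F$ and the $x_e^5$ has the origin as its only base point. By Bertini's theorem, the hypersurface $f=0$ is smooth away from the origin for general $\alpha_e$. Near the origin $f$ vanishes on its critical locus, so the critical point is isolated.

Fix $e=(i,j)$, and introduce six variables $\theta_{i'j'}$ with $i'\ne i$, $j'\neq j$. They generate the maximal ideal $\mathfrak n$ of $\mathbb C[[\theta]]$. Define $\varphi:\mathbb C[[x]]\to\mathbb C[[\theta]]$ by
$$x_{ij'}\mapsto\prod_{i'\ne i}\theta_{i'j'},\qquad x_{i'j}\mapsto\prod_{j'\ne j}\theta_{i'j'},$$
with the other seven variables sent to zero. The map $\varphi$ kills $J_e$, and hence all first derivatives of $F$. It sends the fourth power of each variable into $\mathfrak n^8$. Since $\mathfrak n^8$ is integrally closed, $\varphi\bigl(\overline{J(f)}\bigr)\subset\mathfrak n^8$.

The only monomials that $\varphi$ sends to the product of all six $\theta_{i'j'}$ are $U_e$ and $V_e$. Hence $\pi(x_eg)$ is the coefficient of this product in $\varphi(g)$, and it vanishes for $g\in\overline{J(f)}$. We obtain $\pi\bigl(\mathfrak m\overline{J(f)}\bigr)=0$, whereas $\pi(f)=1$. $\Box$

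The proof shows that $\pi$ has Property $(\mathrm Q_2)$. Our first main theorem says that this property alone suffices to produce prime ideals.

**Theorem 2.2.** *Suppose that a finite map $\pi:S\to\mathbb F$ has Property $(\mathrm Q_k)$. Then there are a power series ring $R$ in finitely many variables over $\Lambda$, with maximal ideal $\mathfrak M$, and a prime ideal $P\subset R$ such that*
$$P^{(k)}\not\subset\mathfrak MP$$
*and $R/P$ is a one-dimensional Gorenstein domain. If $\Lambda$ is a discrete valuation ring, $R/P$ can be taken finite and flat over $\Lambda$.*

The second main theorem supplies the required algebras.

**Theorem 2.3.** *For every $\Lambda$ and every $k\ge1$ there is a finite map with Property $(\mathrm Q_k)$ on the polynomial ring in $12^{k-1}$ variables.*

Combining the two theorems, we obtain the following.

**Corollary 2.4.** *The conclusion of Theorem 2.2 holds for every $k\ge2$ over every field and every complete discrete valuation ring. In particular, the Eisenbud–Mazur conjecture fails for prime ideals in power series rings over $\mathbb C$.*

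The next consequence is derived at the end of Section 3.

**Corollary 2.5.** *Over every field there is an integral algebraic curve with a local ring that has a non-trivial evolution. Over every complete discrete valuation ring, in particular over $\mathbb Z_p$ for every prime $p$, there is a finite flat local Gorenstein domain that has a non-trivial evolution.*

**Remark 2.6.** Let $\Lambda$ be a field of characteristic zero, and let (2.1) hold with $k\ge2$. Then $\partial F/\partial x_i\in I_j(\pi)$ for all $i,j$, so these derivatives lie in the socle of $A_\pi$. Every derivation $D$ of $A_\pi$ that preserves the maximal ideal therefore satisfies
$$D(F)=\sum_iD(x_i)\,\partial F/\partial x_i=0.$$
In particular, $A_\pi$ has no Euler derivation and is not graded in the sense of [I].

In Proposition 2.1, each quotient $A_\pi/\operatorname{Ann}(x_e)$ is graded, with weight $2$ for the variables of $U_e$ and weight $3$ for those of $V_e$. Weights making all twelve binomials $V_e-U_e$ homogeneous would give all lines the same total weight $w$. Summing over the rows and over the columns would then give $3w=4w$.

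## 3. Proof of Theorem 2.2

Fix $F$ as in (2.1) and write $I_j:=I_j(\pi)$. Choose $M\geq1$ with $\pi(\mathfrak m^M)=0$, so that $\mathfrak m^M\subset I_j$ for all $j$. Let $g_{j1},\dots,g_{jq}$ generate $I_j$. There are forms $\Phi_j$ of degree $k$ in $q$ variables, with coefficients in $S$, such that
$$F=\Phi_j(g_{j1},\dots,g_{jq}),\qquad j=1,\dots,n.$$

Introduce new variables $s_j$ and $a_{ji}$, for $1\le j\le n$ and $1\le i\le q$, and set
$$\beta:=s_1^k+\dots+s_n^k,\qquad h_{ji}:=s_jg_{ji}-\beta a_{ji}.$$
The equations $h_{ji}=0$ describe an affine modification in the sense of [KZ]. Expanding, we find
$$\Phi_j(h_{j1},\dots,h_{jq})=s_j^kF+\beta H_j,$$
where $H_j$ is a polynomial in the ideal generated by $a_{j1},\dots,a_{jq}$. Summation over $j$ gives
$$\sum_{j=1}^n\Phi_j(h_{j1},\dots,h_{jq})=\beta\widetilde F,\qquad\widetilde F:=F+\sum_{j=1}^nH_j.\tag{3.1}$$

Let $R$ be a power series ring over $\Lambda$ whose variables include $x$, $s$, $a$, and let $\mathfrak M$ be its maximal ideal. Define $\widetilde\pi:R\to\mathbb F$ by setting all variables other than $x$ to zero and then applying $\pi$. We have $\widetilde\pi(\mathfrak M^M)=0$ and $\widetilde\pi(\widetilde F)=1$. We look for a prime $P\subset R$ satisfying
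$$h_{ji}\in P\ \text{ for all }j,i,\qquad\beta\notin P,\qquad\widetilde\pi(\mathfrak MP)=0.\tag{3.2}$$
For such a prime, (3.1) gives $\beta\widetilde F\in P^k$, and therefore
$$\widetilde F\in P^{(k)}\setminus\mathfrak MP.$$
We first find $P$ with one-dimensional quotient, and then make the quotient Gorenstein.

**Proposition 3.1.** *The ring $R:=\Lambda[[x,s,a]]$ has a prime ideal $P$ satisfying* (3.2) *with $\dim R/P=1$. If $\Lambda$ is a discrete valuation ring, then $R/P$ is finite and flat over $\Lambda$.*

The proof uses two lemmas. Take further variables $y_1,\dots,y_n$, and define $\Psi:R\to\Lambda[[y,s]]$ by
$$\Psi(x_i):=\beta y_i,\qquad\Psi(s_j):=s_j,\qquad\Psi(a_{ji}):=s_j\,\frac{g_{ji}(\beta y)}{\beta}.$$
Since $g_{ji}\in\mathfrak m$, the right-hand sides are polynomials without constant term. Thus $\Psi$ is well defined, and $\Psi(h_{ji})=0$.

Put $L:=(k+1)M$. Let $\mathfrak n$ be the maximal ideal of $\mathbb F[[y,s]]$, and denote reduction modulo $\varpi$ by a bar.

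**Lemma 3.2.** *If $G\in R$ and $\overline{\Psi(G)}\in\mathfrak n^L$, then $\widetilde\pi(x_jG)=0$ for all $j$.*

**Proof:** The terms of $G$ of degree at least $L$ affect neither the hypothesis nor the conclusion, so we may assume that $G$ is a polynomial. Fix $j$ and let $B:=S/(I_j+\varpi S)$. Define a homomorphism $\rho:\Lambda[y,s]\to B[\tau,\tau^{-1}]$ by
$$\rho(y_i):=\tau^{-k}x_i,\qquad\rho(s_j):=\tau,\qquad\rho(s_l):=0\ \text{ for }l\ne j.$$
Then $\rho(\beta)=\tau^k$ and $\rho\Psi(x_i)=x_i$. Moreover, for all $l$ and $i$ we have
$$\tau^k\,\rho\Psi(a_{li})=\rho(s_l)\,g_{li}(x)=0,$$
because $\rho(s_l)=0$ for $l\neq j$ and $g_{ji}=0$ in $B$. Hence $\rho\Psi(G)$ is obtained from $G$ by setting $s_j=\tau$ and setting all $a_{li}$ and all other $s_l$ to zero. Its coefficient of $\tau^0$ is the class of $G(x,0,0)$ in $B$.

Now consider a monomial $y^\alpha s^\gamma$ of degree at least $L$. It is killed by $\rho$ if $|\alpha|\ge M$ or if it involves some $s_l$ with $l\neq j$. Otherwise its image is $\tau^{\gamma_j-k|\alpha|}x^\alpha$, where
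$$\gamma_j-k|\alpha|\ge L-(k+1)|\alpha|>0.$$
By hypothesis, $\overline{\Psi(G)}$ is a linear combination of such monomials. So the coefficient of $\tau^0$ in $\rho\Psi(G)$ vanishes. This means that $G(x,0,0)\in I_j+\varpi S$, and therefore $\pi(x_jG(x,0,0))=0$. $\Box$

Next we restrict $\Psi$ to a monomial curve, by a Kronecker substitution. Denote the $2n$ variables $y,s$ by $z_0,\dots,z_{2n-1}$, and set
$$N:=L^{2n},\qquad w_i:=N+L^i\quad(0\le i\le 2n-1).$$
Let $\mathcal O:=\Lambda[[t]]$ if $\Lambda$ is a field, and $\mathcal O:=\Lambda[t]/(t^{LN}-\varpi)$ otherwise. In both cases $\mathcal O$ is a complete discrete valuation ring with uniformizer $t$, and
$$\mathcal O/(t^{LN})=\mathbb F[t]/(t^{LN}).$$
Define $\kappa:\Lambda[[y,s]]\to\mathcal O$ by $\kappa(z_i):=t^{w_i}$.

**Lemma 3.3.** *We have $\kappa(\beta)\ne0$. If $\kappa(H)=0$, then $\overline H\in\mathfrak n^L$.*

**Proof:** The element $\kappa(\beta)$ is a sum of powers of $t$ with distinct exponents, so it is non-zero.

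The monomial $z^\alpha$ is sent to $t^m$ with $m=|\alpha|N+\sum_i\alpha_iL^i$. If $|\alpha|\ge L$, then $m\ge LN$. If $|\alpha|<L$, then $\sum_i\alpha_iL^i<N$. In that case $m<LN$, and the $\alpha_i$ are the last $2n$ digits of $m$ in base $L$. Hence the monomials of degree less than $L$ have linearly independent images in $\mathbb F[t]/(t^{LN})$, and all other monomials have image zero there. The second assertion follows. $\Box$

**Proof of Proposition 3.1:** Let $P:=\ker(\kappa\circ\Psi)$. This ideal is prime, it contains all $h_{ji}$, and it does not contain $\beta$. By Lemmas 3.3 and 3.2 we have $\widetilde\pi(x_jP)=0$ for all $j$. The remaining generators $\varpi$, $s_j$, $a_{ji}$ of $\mathfrak M$ multiply all of $R$ into $\ker\widetilde\pi$. Thus (3.2) holds.

The ring $T:=R/P$ is a subring of $\mathcal O$. If $\Lambda$ is a field, then $T$ contains $\Lambda[[\kappa(s_1)]]$, so $\mathcal O$ is finite over $T$ and $\dim T=1$. Otherwise $\Lambda\subset T\subset\mathcal O$, where $\mathcal O$ is a finite free $\Lambda$-module. Then $T$ is finite and flat over $\Lambda$, and again $\dim T=1$. $\Box$

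To complete the proof of Theorem 2.2, we use a known way of forming a Gorenstein quadratic extension from a canonical ideal (cf. [BDS]).

**Proposition 3.4.** *Let $R$, $P$ and $T=R/P$ be as above. There are a power series ring $R'=R[[u_1,\dots,u_m]]$ and a prime $P'\subset R'$ satisfying* (3.2) *such that $R'/P'$ is a Gorenstein domain that contains $T$ and is finite over it.*

**Proof:** We use the following facts from [BH, Section 3.3].

- The one-dimensional complete local domain $T$ has a canonical module $\omega$. It can be realized as an ideal of $T$, and $\operatorname{Hom}_T(\omega,\omega)=T$.
- A Cohen–Macaulay local ring $T'$ that is a finite extension of $T$ has canonical module $\operatorname{Hom}_T(T',\omega)$. It is Gorenstein if this module is isomorphic to $T'$.

The fraction field $K$ of $T$ carries a non-trivial discrete valuation, so it contains a non-square. Multiplying by a suitable square, we obtain a non-square $\delta\in\mathfrak M^MT$. Let $\zeta^2=\delta$ and put
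$$T':=T\oplus\omega\zeta\subset K(\zeta).$$
This is a domain finite over $T$. Hence it is complete, local and one-dimensional, and so Cohen–Macaulay.

Let $p:T'\to\omega$ be the map $b+w\zeta\mapsto w$. The multiple $(b+w\zeta)\cdot p$ sends $1$ to $w$, and sends $w'\zeta$ to $bw'$. Since $\operatorname{Hom}_T(\omega,\omega)=T$, the module $\operatorname{Hom}_T(T',\omega)$ is freely generated by $p$ over $T'$. Thus $T'$ is Gorenstein.

Choose generators $\omega_1,\dots,\omega_m$ of $\omega$. Extend $R\to T$ to a surjection $R'\to T'$ by $u_i\mapsto\omega_i\zeta$, and let $P'$ be its kernel. Since $P'\cap R=P$, the first two conditions in (3.2) hold.

The map $T'\to T/\delta T$ given by $b+w\zeta\mapsto b$ is a ring homomorphism. Therefore every $G\in P'$ satisfies $G|_{u=0}\in P+\mathfrak M^M$. If $\mathfrak M'$ denotes the maximal ideal of $R'$, it follows that
$$\widetilde\pi(\mathfrak M'P')\subset\widetilde\pi(\mathfrak MP+\mathfrak M^{M+1})=0.$$
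This is the third condition. $\Box$

If $\Lambda$ is a discrete valuation ring, then $T'$ is finite and torsion-free over $\Lambda$, hence flat. Theorem 2.2 now follows from Propositions 3.1 and 3.4. $\Box$

**Proof of Corollary 2.5:** Take a map with Property $(\mathrm Q_2)$, which exists by Theorem 2.3. If $\Lambda$ is a field, let $P$ be the prime of Proposition 3.1. Otherwise let $P$ be the prime of Proposition 3.4. Let $R_0$ be the polynomial ring in the same variables, localized at the ideal generated by $\varpi$ and these variables. Set
$$P_0:=P\cap R_0,\qquad T_0:=R_0/P_0.$$
If $\Lambda$ is a field, then $T_0$ is a localization of a non-constant subalgebra of $\Lambda[t]$, so it is a local ring of an integral curve. Otherwise $T_0=T'$ by Nakayama's lemma, since $T'$ is finite over $\Lambda$ and $R_0$ maps onto the Artinian ring $T'/\varpi T'$.

By (3.1) we have $\beta\widetilde F\in P_0^2$, so $\widetilde F\in P_0$. By (3.2), the set $P_1:=P_0\cap\ker\widetilde\pi$ is an ideal of $R_0$, and
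$$P_0=P_1+\Lambda\widetilde F\neq P_1.$$
Put $\Omega:=\Omega_{R_0/\Lambda}$. Differentiating the relation $\beta\widetilde F\in P_0^2$ gives $\beta\,d\widetilde F\in P_0\Omega$. The module $\Omega/P_0\Omega$ is free over the domain $T_0$, and $\beta\ne0$ in $T_0$. Hence $d\widetilde F\in P_0\Omega$, and
$$\Omega_{(R_0/P_1)/\Lambda}\otimes T_0=\Omega/(P_0\Omega+R_0\,dP_1)=\Omega/(P_0\Omega+R_0\,dP_0)=\Omega_{T_0/\Lambda}.$$
Thus $R_0/P_1\to T_0$ is a non-trivial evolution. $\Box$

## 4. Proof of Theorem 2.3

We argue by induction on $k$, substituting twelve copies of the polynomial of the previous step into (1.2).

For $k=1$ take $S=\Lambda[x]$ and $F=x$, and let $\pi(g)$ be the residue of the coefficient of $x$ in $g$. Then $I_1(\pi)=(x)$, and (2.1) holds.

Now let $\pi$ and $F$ satisfy (2.1) on $S=\Lambda[x_1,\dots,x_n]$. Note that $F\in\mathfrak m^k$. Set
$$S':=\bigotimes_{e\in\mathcal E}S.$$
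This is a polynomial ring in $12n$ variables $x_{e,j}$, divided into twelve blocks indexed by $\mathcal E$. Let $F_e$ be the copy of $F$ in block $e$. For every line $v$ of $\mathcal E$ define
$$F_v:=\prod_{e\in v}F_e,\qquad\pi_v\Bigl(\bigotimes_eg_e\Bigr):=\prod_{e\in v}\pi(g_e)\prod_{e\notin v}\varepsilon(g_e).$$
Each $\pi_v$ is finite. We claim that
$$\pi':=\sum_v\pi_v,\qquad F':=\sum_{v\text{ a column}}F_v-\sum_{v\text{ a row}}F_v$$
satisfy (2.1) with $k+1$ in place of $k$.

No line contains another, and $\varepsilon(F)=0$. Hence $\pi_v(F_w)$ equals $1$ for $v=w$ and $0$ otherwise. Therefore
$$\pi'(F')=4-3=1.$$

Fix a variable $\xi=x_{e,j}$, and let $r$ and $c$ be the row and the column through $e$. Put
$$U:=\prod_{f\in r\setminus\{e\}}F_f,\qquad V:=\prod_{f\in c\setminus\{e\}}F_f.$$
Let $J\subset S'$ be the ideal generated by

(a) the copy of $I_j(\pi)$ in block $e$,

(b) all variables in the six blocks outside $r\cup c$,

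(c) the polynomial $V-U$.

All these generators have zero constant term. We show that $\pi'(\xi J)=0$.

If $e\notin v$, then $\pi_v(\xi S')=0$. So for every $g\in S'$ we have
$$\pi'(\xi g)=\pi_r(\xi g)+\pi_c(\xi g).$$
Both summands vanish when $g$ is a multiple of a generator of type (a) or (b). For the generator (c), let $g=\bigotimes_fg_f$. Identity (2.2) gives
$$\pi_r(\xi Ug)=\pi(x_jg_e)\prod_{f\neq e}\varepsilon(g_f)=\pi_c(\xi Vg),$$
while $\varepsilon(F)=0$ gives
$$\pi_r(\xi Vg)=0=\pi_c(\xi Ug).$$
Hence $\pi'(\xi(V-U)g)=0$. Thus $J$ is contained in the ideal $I_{e,j}(\pi')$ attached to the variable $\xi$.

It remains to show that $F'\in J^{k+1}$. We have
$$F'=F_e\,(V-U)+\sum_{v\not\ni e}\pm F_v.$$
The first term lies in $J^{k+1}$, because $F\in I_j(\pi)^k$. By $(*)$, each remaining term has at least two factors $F_f$ with $f\notin r\cup c$. Each such factor lies in $J^k$, by (b) and the inclusion $F\in\mathfrak m^k$. So these terms lie in $J^{2k}\subset J^{k+1}$.

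Therefore $\pi'$ has Property $(\mathrm Q_{k+1})$, and the induction is complete. $\Box$
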